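\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}\newcommand{\si}{\sigma}\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\bP}{\mathbf P}\newcommand{\bL}{\mathbf L}
\newcommand{\sT}{\mathsf T}\newcommand{\sD}{\mathsf D}
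\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\vol}{Vol}\DeclareMathOperator{\dv}{div}

\title{\textbf{A homotopy equivalence between the Almgren--Pitts and the Allen--Cahn min-max theories}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Dey proved that the Allen--Cahn widths of a closed Riemannian manifold converge to the Almgren--Pitts widths. We show that this equality of numbers comes from an equivalence of filtered spaces. We construct continuous maps in both directions between the Caccioppoli sets, filtered by perimeter, and $H^1$, filtered by the Allen--Cahn energy. The maps are inverse to each other up to filtered homotopy, and they commute with all isometries and with the change of sign. At bounded levels they raise the filtration by a factor $1+O(\ve^2)$ in one direction and $1+O(\ve|\log\ve|)$ in the other. Both powers of $\ve$ are optimal. If $a$ is not the mass of a stationary integral varifold, the two sublevel sets at level $a$ are equivariantly homotopy equivalent for all small $\ve$.
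\end{abstract}

\section{Introduction}

The min-max theory of Almgren \cite{Alm}, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} finds minimal hypersurfaces in a closed Riemannian manifold $(M^{n+1},g)$ by using the topology of the space of cycles. The widths record the levels of area at which the homotopy classes of this space first appear. They are central to the solution of Yau's conjecture by Marques--Neves \cite{MN} and Song \cite{Song}. The sublevel sets of the area have more topology than the widths detect, and this topology enters the Morse inequalities of Marques, Montezuma and Neves \cite{MMN}.

A second approach, due to Guaraco \cite{Gua} and Gaspar--Guaraco \cite{GG}, replaces the area by the Allen--Cahn energy
\[
E_\ve(u)=\int_M \frac{\ve}{2}|\nabla u|^2+\frac{W(u)}{\ve},\qquad \cE_\ve=\frac{E_\ve}{2\si},\qquad 2\si=\int_{-1}^1\sqrt{2W},
\]
where $W$ is an even double well potential. A double cover $\tilde X\to X$ of a cubical complex determines an Almgren--Pitts width $\bL_{AP}(\Pi)$ and an Allen--Cahn width $\bL_\ve(\tilde\Pi)$; we refer to Section 2 for the definitions. They are related as follows.

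\begin{thm}\label{thm known}
Let $n\geq 2$.
\begin{itemize}
\item[(i)] (\cite{Gua,GG}; see \cite[Theorem 1.1]{Dey}) $\ \bL_{AP}(\Pi)\leq \frac1{2\si}\liminf_{\ve\to0}\bL_\ve(\tilde\Pi)$.
\item[(ii)] (Dey \cite[Theorem 1.2]{Dey}) $\ \frac1{2\si}\limsup_{\ve\to0}\bL_\ve(\tilde\Pi)\leq \bL_{AP}(\Pi)$.
\end{itemize}
\end{thm}

This comparison was used by Chodosh and Mantoulidis \cite{CM} in their work on the widths of surfaces. It has been extended to the half-volume spectrum by Talipov \cite{Tal1}, and to equivariant widths by Caju, Gaspar and Marx-Kuo \cite{CGM}. These results compare min-max values. Dey's proof discretizes one sweepout and interpolates cell by cell, with errors depending on the sweepout and on the dimension of its domain.

Here we compare the spaces themselves. Throughout, $M$ is connected, $n\geq1$, and $K\geq0$ satisfies $\Ric\geq -Kg$. Let $\cC$ be the space of Caccioppoli sets, regarded as functions with values $\pm1$, with the $L^1$ topology, and let $\bP$ be the perimeter. The group $G=\operatorname{Isom}(M,g)\times\Z_2$ acts on $\cC$ and on $H^1(M)$, the second factor by $u\mapsto -u$. The quotient $\cZ=\cC/\Z_2$ is the space of mod $2$ boundaries with the flat topology, and $\bP$ descends to the mass.

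\begin{defn}\label{def equiv}
Let $Y,Y'$ be $G$-spaces with invariant functions $f,f'$ taking values in $[0,\infty]$. Let $A,B\geq1$, $\eta\geq0$, and put $\alpha(a)=Aa+\eta$, $\beta(a)=Ba+\eta$. We say that $(Y,f)$ and $(Y',f')$ are \emph{$(A,B,\eta)$-equivalent below $\La$} if there are continuous $G$-equivariant maps
\[
R:\{\alpha(f)\leq\La\}\to Y',\qquad S:\{\beta(f')\leq\La\}\to Y
\]
with the following properties.
\begin{itemize}
\item[(i)] $f'\circ R\leq\alpha(f)$ and $f\circ S\leq\beta(f')$.
\item[(ii)] On $\{\beta(\alpha(f))\leq\La\}$, the inclusion is joined to $SR$ by an equivariant homotopy $h_s$ with $f\circ h_s\leq\beta(\alpha(f))$.
\item[(iii)] On $\{\alpha(\beta(f'))\leq\La\}$, the inclusion is joined to $RS$ by an equivariant homotopy $h'_s$ with $f'\circ h'_s\leq\alpha(\beta(f'))$.
\end{itemize}
\end{defn}

This is a form of the interleavings used in persistent homology \cite{CSGO}. Our main theorem is the following.

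\begin{thm}\label{thm main}
There are $c,C>0$, depending only on $(M,g)$ and $W$, with the following property. If $\La\geq1$, $0<\ve\leq c/\La$ and $\eta>0$, then $(\cC,\bP)$ and $(H^1(M),\cE_\ve)$ are $(A,B,\eta)$-equivalent below $\La$, where
\[
A=1+CK\ve^2,\qquad B=1+C\ve\La\,|\log(\ve\La)|.
\]
\end{thm}

No parameter space appears in the statement. One pair of maps transports all families and all homotopies between them. The maps descend to the quotients by $\Z_2$ and restrict to the fixed set of every subgroup of $G$. Section \ref{sec sharp} shows that in every dimension $A$ cannot in general be replaced by $1+o(\ve^2)$, nor $B$ by $1+o(\ve)$. These examples use the equivariance. We do not know whether the logarithm can be removed.

At a regular level of the area there is no loss at all. Write $\cC^a=\{\bP\leq a\}$, $\cZ^a=\cC^a/\Z_2$ and $\cA^a_\ve=\{u\in H^1(M):\cE_\ve(u)\leq a\}$.

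\begin{thm}\label{thm regular}
Suppose $a>0$ is not the mass of a stationary integral $n$-varifold in $M$. Then $\cC^a$ and $\cA^a_\ve$ are $G$-homotopy equivalent for all sufficiently small $\ve$. In particular, $\cZ^a$ and $\cA^a_\ve/\Z_2$ are homotopy equivalent.
\end{thm}

The first consequence is a non-asymptotic form of Dey's theorem, uniform in the parameter space.

\begin{cor}\label{cor width}
Let $n\geq2$. There are $c,C>0$, depending only on $(M,g)$ and $W$, such that for every double cover $\tilde X\to X$, if $L=\bL_{AP}(\Pi)$ and $\theta=\ve(1+L)\leq c$, then
\[
(1-C\theta|\log\theta|)\,L\leq\frac1{2\si}\bL_\ve(\tilde\Pi)\leq(1+CK\ve^2)\,L .
\]
The same holds with the volume spectrum $\om_p$ and the phase transition spectrum $c_\ve(p)$ in place of $\bL_{AP}(\Pi)$ and $\bL_\ve(\tilde\Pi)$.
\end{cor}

The second concerns the area alone. For generic metrics and $3\leq n+1\leq7$, it is proved in \cite{MMN} that each Betti number of a sublevel set is finite. The next statement covers every metric, every dimension and all degrees at once.

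\begin{cor}\label{cor finite}
For $0\leq a<b$, the inclusion $\cZ^a\to\cZ^b$ factors up to homotopy through a finite complex. Hence the image of $\bigoplus_jH_j(\cZ^a;\Z)$ in $\bigoplus_jH_j(\cZ^b;\Z)$ is finitely generated. If $a$ is as in Theorem \ref{thm regular}, one can take $b=a$.
\end{cor}

The proof of Theorem \ref{thm main} uses flows in place of discretization. There is one potential, with Gaussian energy profile, for which the heat flow almost decreases the energy while $\ve$ increases from $0$. This computation is modelled on the semigroup proof by Bakry and Ledoux \cite{BL} of Bobkov's inequality \cite{Bob}. (Talipov \cite{Tal2} applies the heat flow to Dey's sweepouts for a different purpose.) In the other direction we run the Allen--Cahn flow while $\ve$ decreases to $0$ in finite time. As in Ilmanen \cite{Ilm}, the flow preserves the sign of the discrepancy. We bound its size by a quadratic inequality for divergence-free tensors, of the kind found by Tartar \cite{Tar} and by De Lellis--Topping \cite{DT}. Finally we deform the potential and the parameter to the given ones. As in Struwe's monotonicity argument \cite{Str}, only the derivative of the energy at critical points matters in this step.

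\section{Notations and Preliminaries}

\subsection{Notations}

\begin{tabular}{ll}
$\cV$ & the measurable functions $M\to[-1,1]$, with the $L^1$ topology\\
$\cC$ & the $BV$ functions $M\to\{\pm1\}$, as a subspace of $\cV$; $\bP(u)=\frac12|Du|(M)$\\
$\cU$ & $H^1(M)\cap\cV$, with the $H^1$ topology\\
$\cS$ & the smooth functions $M\to(-1,1)$, with the $C^\infty$ topology\\
$\chi_\la(u)$ & $\max\{-1,\min\{1,\la u\}\}$\\
$t_\pm$ & $\max\{\pm t,0\}$
\end{tabular}

\medskip
The sets $\cC^a$ are compact. The map $(\la,u)\mapsto\chi_\la(u)$ is continuous into $H^1(M)$; see \cite[Section 3.6]{Dey}. References to \cite{Dey} follow the numbering of the arXiv version of April 2020.

\subsection{The Allen--Cahn energy}\label{sec AC}

As in \cite{Dey}, a potential $W$ is \emph{admissible} if it is smooth, even and non-negative, its only critical points are $0,\pm1$, and $W(\pm1)=0<W''(\pm1)$. Convex combinations of admissible potentials are admissible. When several potentials are in use we write $\si_W$ and $\cE^W_\ve$. The energy density and the discrepancy of $u$ are
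\[
e=\frac\ve2|\nabla u|^2+\frac{W(u)}\ve,\qquad \xi=\frac\ve2|\nabla u|^2-\frac{W(u)}\ve .
\]
Thus $|\xi|\leq e$ and $\ve\,\partial_\ve E_\ve(u)=\int_M\xi$.

The energy does not increase along the segment from $u$ to $\chi_1(u)$. Hence $(\cU,\cE_\ve)$ and $(H^1(M),\cE_\ve)$ are $(1,1,0)$-equivalent below every level, and $\cA^a_\ve$ retracts onto $\cA_\ve^a\cap\cU$ by an equivariant deformation. We may therefore change $W$ outside $[-1,1]$. From now on we assume that admissible potentials have $W''(t)>0$ for $|t|\geq1$, with $W''$ constant for large $|t|$.

\subsection{The widths}

Let $X$ be a finite cubical complex and $\tilde X\to X$ a double cover. Let $\Pi$ be the class of maps from $X$ to the mod $2$ boundaries, continuous in the $\mathbf F$-metric, which induce this cover. Each of them lifts to a continuous odd map $\tilde X\to\cC$. Let $\tilde\Pi$ be the class of continuous odd maps $\tilde X\to H^1(M)\setminus\{0\}$. Then
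\[
\bL_{AP}(\Pi)=\inf_{\Phi\in\Pi}\sup_X\mathbf M\circ\Phi,\qquad \bL_\ve(\tilde\Pi)=\inf_{h\in\tilde\Pi}\sup_{\tilde X}E_\ve\circ h .
\]
The numbers $\om_p$ and $c_\ve(p)$ are the infima of these widths over the covers of $\Z_2$-index at least $p+1$; see \cite[Section 6]{GG} and \cite[Section 3.6]{Dey}.

\subsection{Convergence of the phase interfaces}

The following theorem will be needed only in Section 4. It is due to Hutchinson--Tonegawa \cite{HT} for constant $f_j$ and to Tonegawa \cite{Ton} in general. For the Riemannian setting see \cite[Appendix B]{Gua} and \cite[Section 3]{BW}.

\begin{thm}\label{thm HT}
Let $W$ be admissible, $\ve_j\to0$, and $f_j\to f$ in $C^2(M)$. Let $u_j$ be uniformly bounded solutions of $\ve_j\Delta u_j-\ve_j^{-1}W'(u_j)=2\si f_j$ with uniformly bounded energy. Then a subsequence of $\cE_{\ve_j}(u_j)$ converges to the mass of an integral $n$-varifold whose generalized mean curvature is bounded by $2\max|f|$.
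\end{thm}

\subsection{Composition of equivalences}\label{sec comp}

All equivalences here are below a fixed $\La$. An $(A_1,B_1,\eta_1)$-equivalence followed by an $(A_2,B_2,\eta_2)$-equivalence gives an $(A_1A_2,B_1B_2,\eta)$-equivalence with $\eta=\max\{A_2\eta_1+\eta_2,\,B_1\eta_2+\eta_1\}$. The maps are $R_2R_1$ and $S_1S_2$. The homotopy in (ii) is $h^1_s$ followed by $S_1h^2_sR_1$, and (iii) is symmetric. Also, an $(A,B,\eta)$-equivalence restricts to a $(1,1,\eta+(\max\{A,B\}-1)\La)$-equivalence.

\section{Proof of the filtered equivalence}

\subsection{An inequality for the stress-energy tensor}

\begin{lem}\label{lem stress}
Let $u$ be smooth, and let $W\geq0$ be smooth near the range of $u$. Put $f=\ve\Delta u-\ve^{-1}W'(u)$ and $E=\int_Me$. Let $\zeta$ be the solution of $\Delta\zeta=e-E/\vol(M)$ with mean zero. Then
\[
\int_M\xi_-e\leq3\int_M\xi_+e+\frac{E^2}{\vol(M)}+2KE\|\zeta\|_\infty+2\int_M|f||\nabla u||\nabla\zeta| .
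\]
\end{lem}

\begin{proof}
The tensor $T=e\,g-\ve\,du\otimes du$ satisfies $\dv T=-f\nabla u$. Pair it with $\nabla^2\zeta$ and use $\ve|\nabla u|^2=e+\xi$. This gives
\begin{align*}
\int(\Delta\zeta)^2=\int e\,\Delta\zeta&=\int\ve\nabla^2\zeta(\nabla u,\nabla u)+\int f\,\nabla u\cdot\nabla\zeta\\
&\leq\frac12\int(e+\xi)^2+\frac12\int|\nabla^2\zeta|^2+\int|f||\nabla u||\nabla\zeta| .
\end{align*}
By Bochner's formula, $\int|\nabla^2\zeta|^2\leq\int(\Delta\zeta)^2+K\int|\nabla\zeta|^2$. Moreover $\int|\nabla\zeta|^2\leq2E\|\zeta\|_\infty$ and $\int(\Delta\zeta)^2=\int e^2-E^2/\vol(M)$. The lemma follows because $e^2-(e+\xi)^2=-\xi(2e+\xi)\geq\xi_-e-3\xi_+e$.
\end{proof}

\subsection{The Gaussian potential and the heat flow}

Let
\[
\vp(y)=(2\pi)^{-1/2}e^{-y^2/2},\qquad\Phi(y)=2\int_0^y\vp,\qquad q_0(y)=\Phi(y/\sqrt2).
\]
Define $W_0$ on $[-1,1]$ by $W_0(q_0(y))=\frac12q_0'(y)^2$ and $W_0(\pm1)=0$. It is even, continuous, smooth on $(-1,1)$ and strictly decreasing on $[0,1]$, although it is not admissible. Put $\cG_\ve=\cE^{W_0}_\ve$ on $\cU$ for $\ve>0$, and $\cG_0=\bP$ on $\cC$.

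We describe $u\in\cS$ also by the functions $y=q_0^{-1}(u)$ and $v=\Phi(y)=\Theta(u)$. Here $\Theta=\Phi\circ q_0^{-1}$ extends to an odd increasing homeomorphism of $[-1,1]$. Let $U=\vp\circ\Phi^{-1}$. Since $q_0'^2=\sqrt{2/\pi}\,\vp$, we have
\begin{equation}\label{eq G}
\cG_\ve(u)=\frac12\int_M\vp(y)\Big(\ve|\nabla y|^2+\frac1\ve\Big)=\frac12\int_M\frac{\ve|\nabla v|^2}{4U(v)}+\frac{U(v)}\ve\ \geq\ \frac12\int_M|\nabla v| .
\end{equation}
The set $\cS$ is dense in $\cU$ and $\cG_\ve$ is continuous on $\cU$. So the bound on the total variation of $v$ holds for all $u\in\cU$. Define
\[
\sT_tu=\Theta^{-1}\big(e^{-t}e^{t\Delta}\,\Theta(u)\big).
\]
This map is $G$-equivariant. It is continuous from $[0,\infty)\times\cV$ to $\cV$, and from $(0,\infty)\times\cV$ to $\cS$.

\begin{pro}\label{pro heat}
Let $0<t\leq1$. If $\ve>0$ and $u\in\cU$, or if $\ve=0$ and $u\in\cC$, then
\begin{equation}\label{eq heat}
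\cG_{\sqrt{\ve^2+2t}}\,(\sT_tu)\leq e^{2Kt}\,\cG_\ve(u)+Ct^{1/4},
\end{equation}
where $C=C(M,g)$. Moreover, $\sT:[0,1]\times\cU\to\cU$ is continuous.
\end{pro}

\begin{proof}
First let $\ve>0$ and $u\in\cS$. Let $v=\Phi(y)$ evolve by the heat equation, and put $Q=|\nabla y|^2$. Then $\partial_ty=\Delta y-yQ$, and Bochner's formula gives
\[
(\partial_t-\Delta)Q=-2|\nabla^2y|^2-2\Ric(\nabla y,\nabla y)-2Q^2-2y\,\nabla y\cdot\nabla Q .
\]
Writing $\vp$ for $\vp(y)$, we deduce
\[
(\partial_t-\Delta)\vp=\vp Q,\qquad(\partial_t-\Delta)(\vp Q)=-\vp\big(Q^2+2|\nabla^2y|^2+2\Ric(\nabla y,\nabla y)\big).
\]
With $r=\sqrt{\ve^2+2t}$, so that $\dot r=1/r$, it follows that
\[
(\partial_t-\Delta)\Big(r\vp Q+\frac\vp r\Big)\leq-\frac{\vp}{r^3}(1-r^2Q)^2+2Kr\vp Q .
\]
Hence $\frac d{dt}\cG_r\leq2K\cG_r$.

It remains to multiply $v$ by $\la=e^{-t}$. The function $U$ is even and concave, and $0\leq U(1-s)\leq Cs^{3/4}$. Therefore $U(v)\leq U(\la v)\leq U(v)+U(\la)$. By \eqref{eq G}, the multiplication increases $\cG_r$ by at most $Ct^{3/4}/r\leq Ct^{1/4}$. This proves \eqref{eq heat} on $\cS$, and by density on $\cU$.

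If $u\in\cC$ has smooth boundary and signed distance function $d$, then $q_0(d/\ve)\to u$ and $\cG_\ve(q_0(d/\ve))\to\bP(u)$ as $\ve\to0$. Every element of $\cC$ is a limit of such sets with convergence of the perimeters \cite[Section 3.1]{Dey}. Passing to the limit in \eqref{eq heat} gives the case $\ve=0$.

Finally, let $t_j\to0$ and $u_j\to u$ in $\cU$. Then $\sT_{t_j}u_j\to u$ in $L^2$, and the potential terms converge. By \eqref{eq heat} with $\ve=1$, we get $\limsup\|\nabla \sT_{t_j}u_j\|_{L^2}\leq\|\nabla u\|_{L^2}$. So the convergence is strong in $H^1$.
\end{proof}

\subsection{A flow with vanishing parameter}

Let $\gamma=1/(4n+4)$.

\begin{pro}\label{pro down}
For every $\La$ there are $\de_0,C_\La>0$ with the following property. For $0<\de\leq\de_0$, $0\leq\ve\leq\de$ and $u\in\cS$ with $\cG_\de(u)\leq\La$, there is a function $\sD_{\de,\ve}u$ such that:
\begin{itemize}
\item[(i)] $\sD_{\de,\de}u=u$, $\sD_{\de,\ve}u\in\cS$ for $\ve>0$, and $\sD_{\de,0}u\in\cC$.
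\item[(ii)] $\sD$ is $G$-equivariant. It is continuous in $(\de,\ve,u)$ as a map into $\cV$, and on $\{\ve>0\}$ as a map into $\cS$.
\item[(iii)] $\cG_\ve(\sD_{\de,\ve}u)\leq\cG_\de(u)+C_\La\de^\gamma$ and $\|\Theta(\sD_{\de,\ve}u)-\Theta(u)\|_{L^1}\leq C_\La\de^{\gamma/2}$.
\end{itemize}
\end{pro}

\begin{proof}
Constants in this proof may depend on $\La$. For $0\leq t<t_*=\de^\gamma/\gamma$, define $\ve=\ve(t)$ by $\ve^\gamma=\de^\gamma-\gamma t$. Thus $\dot\ve/\ve=-\ve^{-\gamma}$. We solve $\partial_tu=\Delta u-\ve^{-2}W_0'(u)$ with the given initial value. In terms of $y$ and $Q=|\nabla y|^2$, the equation is
\begin{equation}\label{eq flow}
\partial_ty=\Delta y+\frac y2\big(\ve^{-2}-Q\big).
\end{equation}
By the maximum principle, $y$ is bounded on compact subintervals of $[0,t_*)$. There $u$ stays in a compact subset of $(-1,1)$, where $W_0$ is smooth. So the solution exists on $[0,t_*)$ and depends continuously on the data. We set $\sD_{\de,\ve(t)}u=u(t)$.

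We normalize the densities by $2\si_{W_0}$, so that $e=\frac12\vp(\ve Q+\ve^{-1})$ and $\xi=\frac12\vp(\ve Q-\ve^{-1})$. Write $\cG=\cG_{\ve(t)}(u(t))$ and $\cI=\int\ve\vp\,(\partial_ty)^2$. Then
\begin{equation}\label{eq dG}
\dot\cG=-\cI-\ve^{-\gamma}\int_M\xi .
\end{equation}

\textbf{Step 1.} \emph{We have $\xi\leq0$ for $t\geq\de$.} Let $w=\ve^2Q$. If $\de_0$ is small, Bochner's formula gives
\[
(\partial_t-\Delta+y\nabla y\cdot\nabla)w\leq w\big(\ve^{-2}(1-w)+2K-2\ve^{-\gamma}\big)\leq w\big(\ve^{-2}(1-w)-1\big).
\]
So the inequality $w\leq1$ is preserved. As long as $m(t)=\max w$ is at least $1$, we have $(1/m)'\geq\de^{-2}-(\de^{-2}-1)/m$ for a.e.\ $t$. Hence
\[
1/m(t)\geq(1-\de^2)^{-1}\big(1-e^{-(\de^{-2}-1)t}\big).
\]
The right side exceeds $1$ at $t=\de$ when $\de$ is small. This proves the claim.

\textbf{Step 2.} \emph{If $t\geq\de$ and $\cG\leq\La+1$, then $\int|\xi|\leq C\ve^\gamma(1+\sqrt\cI)$.} By Step 1, $e\leq1/\ve$. So the function $\zeta$ of Lemma \ref{lem stress} satisfies
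\[
\|\zeta\|_{C^1}\leq C\|e\|_{L^{2n+2}}\leq C\ve^{2\gamma-1}.
\]
Also $\int|f||\nabla u|\leq C\int\ve\vp|\partial_ty||\nabla y|\leq C\sqrt\cI$. The lemma gives $\int|\xi|e\leq C\ve^{2\gamma-1}(1+\sqrt\cI)$. Define $L\geq1$ by $\vp(L)=\ve^\gamma$. On $\{|y|\leq L\}$ we have $e\geq\frac12\ve^{\gamma-1}$, so the desired bound holds on this set.

For the complement, write \eqref{eq flow} as $\ve\,\partial_ty=\ve\Delta y+y|\xi|/\vp$. Multiply by $\psi(y)$, where $\psi$ is odd and $\psi(y)=\min\{y,1\}\min\{\vp(L),\vp(y)\}$ for $y\geq0$. We have $|\psi|\leq\vp$ and $\psi'\leq C\vp(L)\vp$. Moreover $y\psi/\vp$ is non-negative, and it is at least $1$ for $|y|\geq L$. Therefore
\[
\int_{\{|y|\geq L\}}|\xi|\leq\int\ve\psi\,\partial_ty+\int\ve\psi'Q\leq C\ve\sqrt\cI+C\ve^\gamma .
\]

\textbf{Step 3.} For $t\leq\de$, \eqref{eq dG} gives $\dot\cG\leq-\cI+2\de^{-\gamma}\cG$. For $t\geq\de$, as long as $\cG\leq\La+1$, Step 2 gives $\dot\cG\leq-\frac12\cI+C$. Since $t_*=\de^\gamma/\gamma$, a continuity argument shows that for small $\de_0$,
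\[
\cG(t)+\frac12\int_0^t\cI\leq\cG(0)+C\de^\gamma\qquad\text{for all }t<t_* .
\]
Next, $\|\partial_tv\|_{L^1}=2\int\vp|\partial_ty|\leq C\sqrt\cI$. So $\|v(t)-v(t')\|_{L^1}\leq C|t-t'|^{1/2}$, and $v(t)$ converges in $L^1$ as $t\to t_*$, uniformly in the data. By \eqref{eq G}, $\int U(v)\leq2\ve\cG\to0$ and $\frac12\int|\nabla v|\leq\cG$. Hence the limit belongs to $\cC$ and has perimeter at most $\cG(0)+C\de^\gamma$. We define $\sD_{\de,0}u$ to be this limit. Properties (i)--(iii) follow.
\end{proof}

\begin{pro}\label{pro small}
Given $\La,\eta>0$, there is an admissible potential $W_1$ such that, for all small $\de$, the spaces $(\cC,\bP)$ and $(\cU,\cE^{W_1}_\de)$ are $(1,1,\eta)$-equivalent below $\La$. The maps $R$, $S$ and the homotopy $h_s$ can be chosen to move points by at most $\eta$ in $L^1$.
\end{pro}

\begin{proof}
We first prove the statement with $\cG_\de$ in place of $\cE^{W_1}_\de$. Set
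\[
R_\de=\sT_{\de^2/2},\qquad S_\de=\sD_{\de,0}\circ\sT_{\de^4}.
\]
Below, $o(1)$ tends to $0$ with $\de$, uniformly at bounded levels. Since $\cG_\de\leq(\de'/\de)\cG_{\de'}$ for $\de\leq\de'$, Proposition \ref{pro heat} gives
\begin{equation}\label{eq short}
\cG_\de(\sT_tu)\leq\cG_\de(u)+o(1)\qquad\text{for }0\leq t\leq\de^4 .
\end{equation}
By Propositions \ref{pro heat} and \ref{pro down}, $R_\de$ and $S_\de$ are continuous and raise the level by $o(1)$. By \eqref{eq G}, the functions at levels at most $\La+1$ lie in a compact subset of $\cV$ independent of $\de$. On this set $\sT_t$ tends uniformly to the identity as $t\to0$. Together with Proposition \ref{pro down}(iii), this shows that $R_\de$ and $S_\de$ move points by $o(1)$ in $L^1$.

Consequently $s\mapsto S_sR_s$, $0<s\leq\de$, extends continuously to $s=0$ by the inclusion. This is the homotopy $h$. For $h'$, first follow $\sT_tu$ from $t=0$ to $t=\de^4$. Then follow
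\[
\sT_{(\de^2-\ve^2)/2}\circ\sD_{\de,\ve}\circ\sT_{\de^4}(u)
\]
as $\ve$ decreases from $\de$ to $0$. This path ends at $R_\de S_\de u$. It is continuous into $\cU$ for $\ve<\de$ because $\sT$ is smoothing, and at $\ve=\de$ by the last assertion of Proposition \ref{pro heat}. Along the whole homotopy $\cG_\de\leq\cG_\de(u)+o(1)$, by \eqref{eq short}, Proposition \ref{pro down}(iii) and \eqref{eq heat}.

Now fix $\la>1$. Choose an admissible $W_1$ so close to $W_0$ in $C^0([-1,1])$ that $W_1/W_0$ on $[-1/\la,1/\la]$, and also $\si_{W_1}/\si_{W_0}$, lie between $1/\la$ and $\la$. Both potentials decrease on $[0,1]$ and vanish at $1$. So for every $\de$,
\[
\cE^{W_1}_\de(\chi_\la u)\leq\la^3\cG_\de(u),\qquad\cG_\de(\chi_\la u)\leq\la^3\cE_\de^{W_1}(u).
\]
The composition $\chi_\la\circ\chi_\la=\chi_{\la^2}$ is joined to the identity of $\cU$ by $\chi_\mu$, $1\leq\mu\leq\la^2$. This homotopy multiplies either energy by at most $\la^4$. We obtain a $(\la^3,\la^3,0)$-equivalence whose maps and homotopies move points by at most $(\la^2-1)\vol(M)$. Take $\la$ close to $1$ and compose as in Section \ref{sec comp}.
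\end{proof}

\subsection{The discrepancy of critical points}

\begin{pro}\label{pro crit}
Let $W$ be admissible. There are $c,C>0$ such that if $\La\geq1$, $\ve\La\leq c$, and $u\in\cU$ is a critical point of $\cE_\ve$ with $\cE_\ve(u)\leq\La$, then
\[
\int_M\xi_+\leq CK\ve^2E_\ve(u),\qquad\int_M\xi_-\leq C\ve\La|\log(\ve\La)|\,E_\ve(u).
\]
The constants depend only on $(M,g)$ and $W$. They are uniform when $W$ ranges over a segment of admissible potentials.
\end{pro}

\begin{proof}
The solutions $\pm1$ are trivial, and $\cE_\ve(0)>\La$ if $c$ is small. So we may assume that $u$ is not constant. Then $|u|<1$, and $u$ vanishes somewhere because $\int W'(u)=0$.

Let $q'=\sqrt{2W(q)}$ with $q(0)=0$. Put $\rho=q'^2$, $b=q''/q'$ and $\om=\sqrt{W''(1)}$. Then $\rho$ is even, $b$ is odd, $\rho'=2b\rho$, and
\begin{equation}\label{eq asym}
C^{-1}\leq\rho(y)e^{2\om y}\leq C,\qquad|b(y)+\om|+|b'(y)|\leq Ce^{-\om y}\qquad\text{for }y\geq0 .
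\end{equation}
In Steps 1--3, derivatives are taken in the metric $\ve^{-2}g$, whose Ricci curvature is at least $-k$, where $k=K\ve^2$. Integrals are always taken with respect to the volume of $g$. Put $y=q^{-1}(u)$, $Q=|\nabla y|^2$ and $D=1-Q$. Then
\begin{align}
\Delta y&=bD,\qquad e=\frac{\rho(1+Q)}{2\ve},\qquad\xi=-\frac{\rho D}{2\ve},\label{eq y}\\
\tfrac12\Delta Q&\geq|\nabla^2y|^2+b'QD-b\,\nabla y\cdot\nabla Q-kQ .\label{eq Boch}
\end{align}
This change of variable is standard; see \cite[Sections 3 and 5]{Gaz} for the Euclidean formulas. We write $E=E_\ve(u)$, and $y_0\geq1$ denotes a large constant depending only on $W$.

\textbf{Step 1.} \emph{We have $Q\leq C$ and $Q\leq1+Ck(1+|y|)$.} The positive functions $1\pm u$ solve linear equations $\Delta w=c(x)w$ with $c$ bounded. The Harnack inequality and the gradient estimate give $|\nabla u|\leq C(1-|u|)$, that is, $Q\leq C$.

For the second bound we use a one-dimensional barrier, in the spirit of \cite{Mod,AX}. The function
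\[
m(y)=\frac2{\rho(y)}\int_y^\infty s\rho(s)\,ds
\]
is even and positive, and $\frac12m'+bm=-y$. By \eqref{eq asym}, $m=y/\om+1/(2\om^2)+O(ye^{-\om y})$ and $m'\to1/\om$ as $y\to\infty$. So $ym'\leq\frac32m+C_0$ on $\R$ for some $C_0$.

Let $\la=\max_M(Q-1)/m(y)$, and suppose $\la>0$. Then $\la\to0$ as $\ve\to0$, uniformly in $u$. Indeed, $Q\leq C$ and $m\to\infty$ take care of large $|y|$. Where $|y|$ is bounded, a failure would give by blow-up a bounded solution on $\R^{n+1}$ violating Modica's inequality $|\nabla u|^2\leq2W(u)$ \cite{Mod}. So we may assume $\la C_0\leq1$.

Put $F=1+\la m$. The function $Q-F(y)$ attains the maximum value $0$. At such a point,
\[
\nabla Q=F'\nabla y,\qquad|\nabla^2y|^2\geq\frac{|\nabla Q|^2}{4Q}=\frac{F'^2}4,\qquad\Delta Q\leq FF''+bF'(1-F).
\]
Let $J=\frac12F'+b(F-1)=-\la y$. Substituting in \eqref{eq Boch} and rearranging gives $FJ'-\frac12F'J\geq-kF$, that is,
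\[
\la\big(F-\tfrac12\la ym'\big)\leq kF .
\]
Since $\frac12\la ym'\leq\frac34F$, we conclude that $\la\leq4k$.

\textbf{Step 2.} Multiplying $\Delta y=bD$ by $\psi(y)$ gives $\int-b\psi=\int(\psi'-b\psi)Q$. Take $\psi$ smooth and odd, with $\psi=e^{-3\om y/2}$ for $y\geq1$. For $|y|\geq y_0$ we have $-b\psi\geq\frac\om2|\psi|$ and $\psi'-b\psi\leq0$. For $|y|\leq y_0$ both integrands are bounded by $C\ve e$. Hence $\int e^{-3\om|y|/2}\leq C\ve E$. With Step 1 and \eqref{eq asym}, this gives
\begin{equation}\label{eq tails}
\int_M\xi_+\leq CkE,\qquad\int_{\{|y|\geq L\}}\xi_-\leq Ce^{-\om L/2}E\quad\text{for }L\geq0 .
\end{equation}
The first inequality is the first assertion of the proposition.

\textbf{Step 3.} \emph{For $L\geq y_0$,}
\begin{equation}\label{eq middle}
\int_{\{|y|\leq L\}}\xi_-\leq CL\Big(\int_{\{|y|\leq y_0\}}\xi_-+kE\Big).
\end{equation}
By \eqref{eq Boch}, $\dv(\rho\nabla D)\leq2\rho Q(k-b'D)$. Multiply by $h(y)\geq0$ and integrate by parts twice:
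\begin{equation}\label{eq test}
\int\rho D\,\big[(h''+2bh'+2b'h)Q+bh'D\big]\leq2k\int\rho Qh .
\end{equation}
Take $h=h_L+L\operatorname{sech}(\om y/2)$. Here $h_L$ is smooth and even, $0\leq h_L\leq L+1$, and $|h_L'|+|h_L''|\leq C$; on $[1,\infty)$ it is convex and non-increasing, and $h_L'=-1$ on $[1,L]$.

By \eqref{eq asym}, if $y_0$ is large (independently of $L$), then for $|y|\geq y_0$ we have $h''\geq0$ and $bh'\geq2|b'|h$. So where $|y|\geq y_0$ and $D\geq0$, the bracket in \eqref{eq test} is at least $bh'(Q+D)=bh'$. This is non-negative, and it is at least $\om/2$ if also $|y|\leq L$. Everywhere else the bracket is bounded in absolute value by $CL$. Now \eqref{eq middle} follows from \eqref{eq y} and the first inequality in \eqref{eq tails}.

\textbf{Step 4.} We return to the metric $g$. Since $y$ vanishes somewhere, Step 1 gives $|y|\leq C/\ve$. Hence $\xi\leq CK\ve\,e\leq e/8$. Let $r$ be the distance from any point of $M$, and let $Z=r^{3/2-n}\nabla r$. The tensor $T$ of Lemma \ref{lem stress} is divergence-free, with $\operatorname{tr}T=ne-\xi$ and $T(\nabla r,\nabla r)\leq e$. For $r\leq r_0(M,g)$, therefore,
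\[
\langle T,\nabla Z\rangle\geq r^{1/2-n}\big(\tfrac12e-\xi-Cr^2e\big)\geq\tfrac14r^{1/2-n}e .
\]
Testing $\dv T=0$ with $Z$ times a fixed cut-off gives $\int r^{1/2-n}e\leq CE$. The Green function of $M$ is bounded by $Cr^{1/2-n}$, so $\|\zeta\|_\infty\leq CE$. Since $e\leq C/\ve$, Lemma \ref{lem stress} and \eqref{eq tails} give
\[
\int\xi_-e\leq CE^2+CK\ve E .
\]
On $\{|y|\leq y_0\}$ we have $e\geq1/(C\ve)$. Combining this with \eqref{eq tails} and \eqref{eq middle},
\[
\int_M\xi_-\leq C\big(L\,\ve\La+e^{-\om L/2}\big)E .
\]
Take $L=\frac2\om|\log(\ve\La)|$. All the estimates above are uniform along a segment of admissible potentials.
\end{proof}

\begin{lem}\label{lem pot}
Let $W_s$ be a segment of admissible potentials. If $u\in\cU$ is a non-constant critical point of $\cE^{W_s}_\ve$, then $|\partial_s\cE^{W_s}_\ve(u)|\leq C\int_M|\xi|$, where $C$ depends only on the segment.
\end{lem}

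\begin{proof}
We drop the index $s$ and denote $\partial_s$ by a dot. Let $\kappa=\dot W-2(\dot\si/\si)W$. Since $e=2W(u)/\ve+\xi$,
\[
2\si\,\dot\cE_\ve(u)=\int\frac{\kappa(u)}\ve-\frac{\dot\si}\si\int\xi .
\]
On $[-1,1]$ we have $|\kappa|\leq CW$, and $\int_{-1}^1\kappa/\sqrt{2W}=0$. So the function
\[
\psi(t)=\frac1{\sqrt{2W(t)}}\int_{-1}^t\frac\kappa{\sqrt{2W}}
\]
has bounded derivative on $(-1,1)$, and $2W\psi'+W'\psi=\kappa$. Multiply the Allen--Cahn equation by $\psi(u)$ and use $\ve|\nabla u|^2=2W(u)/\ve+2\xi$. This gives $\int\kappa(u)/\ve=-2\int\psi'(u)\xi$.
\end{proof}

\subsection{Continuation and proof of Theorem \ref{thm main}}

\begin{lem}\label{lem cont}
Let $F_s=\cE^{W_s}_{\ve_s}$, $0\leq s\leq1$, where $W_s$ is a segment of admissible potentials and $\ve_s>0$ is smooth in $s$. Suppose $\la_\pm(s)\geq0$ are continuous and
\[
\pm\,\partial_sF_s(u)\leq\la_\pm(s)F_s(u)
\]
at every critical point $u\in\cU$ of $F_s$ with $F_s(u)\leq\La$. Then for every $\eta>0$, the spaces $(\cU,F_0)$ and $(\cU,F_1)$ are $(e^{\int\la_+},e^{\int\la_-},\eta)$-equivalent below $\La$.
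\end{lem}

\begin{proof}
Fix $\mu\geq\sup\ve_s^{-2}|W_s''|$, and give $H^1(M)$ the norm $\|u\|^2=\int|\nabla u|^2+\mu u^2$. Then $\nabla F_s(u)=c_s(u-N_su)$, where
\begin{equation}\label{eq grad}
c_s=\frac{\ve_s}{2\si_{W_s}},\qquad N_su=(\mu-\Delta)^{-1}\big(\mu u-\ve_s^{-2}W_s'(u)\big).
\end{equation}
The maps $N_s$ are Lipschitz and equivariant. They send bounded subsets of $H^1$ to bounded subsets of $H^2$. By the maximum principle they preserve $\cU$.

Any sequence $u_j\in\cU$ with $F_{s_j}(u_j)\leq\La$ and $\|u_j-N_{s_j}u_j\|\to0$ therefore has a subsequence converging to a critical point. Also $\partial_sF_s$ is continuous, and bounded on $\{F_s\leq\La\}$. Hence for every $\eta'>0$ there is $m>0$ such that
\[
\pm\,\partial_sF_s(u)\leq\la_\pm(s)F_s(u)+\eta'+mc_s\|u-N_su\|^2\qquad\text{whenever }u\in\cU,\ F_s(u)\leq\La .
\]
Let $U_{s_0,s_1}$ be the solution operator, from $s_0$ to $s_1$, of the ordinary differential equation
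\[
\frac{du}{ds}=\pm m\,(N_su-u),
\]
where the sign is that of $s_1-s_0$. It is equivariant and continuous in $(s_0,s_1,u)$. It preserves $\cU$, which is closed, convex and invariant under $N_s$. Along a solution, $\pm\frac d{ds}F_s(u)\leq\la_\pm F_s(u)+\eta'$ as long as $F_s(u)\leq\La$. For small $\eta'$, Gronwall's inequality shows that
\[
R=U_{0,1},\qquad S=U_{1,0},\qquad h_s=U_{s,0}\circ U_{0,s},\qquad h'_s=U_{1-s,1}\circ U_{1,1-s}
\]
satisfy Definition \ref{def equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix $\La$, $\ve$ and a small $\eta'>0$. Let $W_1$ be given by Proposition \ref{pro small} for $\La$ and $\eta'$, and let $\de<\ve$ be small. Consider the chain
\[
(\cC,\bP)\ \sim\ (\cU,\cE^{W_1}_\de)\ \sim\ (\cU,\cE^W_\de)\ \sim\ (\cU,\cE^W_\ve)\ \sim\ (H^1(M),\cE^W_\ve).
\]
The first link is a $(1,1,\eta')$-equivalence, and the last is given in Section \ref{sec AC}.

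For the second link, apply Lemma \ref{lem cont} to the segment from $W_1$ to $W$, with $\ve_s=\de$. By Proposition \ref{pro crit} and Lemma \ref{lem pot}, we can take $\la_\pm=C(W_1)\,\de\La|\log(\de\La)|$. If $\de$ is small, Section \ref{sec comp} turns this into a $(1,1,\eta')$-equivalence.

For the third link, keep $W$ fixed and let $\ve_s$ increase from $\de$ to $\ve$. Since $\ve\,\partial_\ve E_\ve=\int\xi$, Proposition \ref{pro crit} allows us to take
\[
\int\la_+=\int_\de^\ve CKt\,dt\leq CK\ve^2,\qquad\int\la_-=\int_\de^\ve C\La|\log(t\La)|\,dt\leq C\ve\La|\log(\ve\La)| .
\]
These constants depend only on $(M,g)$ and $W$. Composing the four links, with $\eta'$ small compared to $\eta$, proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm regular}}

The difficulty is that the perimeter is only lower semicontinuous, so its sublevel sets cannot be deformed by a gradient flow. We obtain a deformation of $\cC^a$ by concatenating infinitely many short ones.

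By Allard's compactness theorem \cite{All}, there is $\tau\in(0,a)$ such that no integral $n$-varifold with mean curvature bounded by $\tau$ has mass in $[a-\tau,a+\tau]$. Let $P=e^\Delta$ and $d(u,u')=\|P(u-u')\|_{L^2}$. Then $d(u,u')\leq C\|u-u'\|_{L^1}$. Since $P$ is injective, $d$ induces the $L^1$ topology on the compact set $\cC^a$. Fix $\la>0$ such that $\|Pf\|_\infty\leq\tau/2$ whenever $\|f\|_{L^2}\leq\la$. All equivalences in this section are below $\La=3a+1$.

\begin{lem}\label{lem retract}
Let $\tilde W$ be admissible and $F=\cE^{\tilde W}_\de$ on $H^1(M)$, where $\de$ is small depending on $\tilde W$. If $a-\tau\leq b\leq b'\leq a+\tau$, there is an equivariant strong deformation retraction of $\{F\leq b'\}$ onto $\{F\leq b\}$. It does not increase $F$, and it moves points by at most $(b'-b)/\la$ in the distance $d$.
\end{lem}

\begin{proof}
Use the inner product on $H^1(M)$ from the proof of Lemma \ref{lem cont}. Let $\cB$ be the set of gradients of the linear forms $u\mapsto\int u\,Pf$ with $\|f\|_{L^2}\leq\la$. It is compact, convex and $G$-invariant.

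If $\nabla F(u)\in\cB$, then $\de\Delta u-\de^{-1}\tilde W'(u)=-2\si_{\tilde W}Pf$ for such an $f$. So $u$ is smooth, and $|u|\leq2$ for small $\de$ by the maximum principle. The functions $Pf$ form a compact subset of $C^2(M)$. By Theorem \ref{thm HT} and the choice of $\tau$ and $\la$, if $\de$ is small there is no such $u$ with $|F(u)-a|\leq\tau$.

Let $\pi$ be the nearest point projection onto $\cB$, and let $Z=\nabla F-\pi(\nabla F)$. This vector field is Lipschitz and equivariant, and it has no zero in $\{|F-a|\leq\tau\}$. That set is bounded. By the compactness of $\cB$ and of the map $N$ in \eqref{eq grad}, $\|Z\|$ has a positive lower bound on it. The defining property of $\pi$ gives
\[
\langle\nabla F,Z\rangle=\|Z\|^2+\max_{w\in\cB}\langle w,Z\rangle=\|Z\|^2+\la\|PZ\|_{L^2}.
\]
So the flow of $-Z$ reaches the level $b$ transversally in bounded time. The $d$-length of a trajectory is at most $1/\la$ times the decrease of $F$. We stop the flow at the level $b$.
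\end{proof}

\begin{pro}\label{pro deform}
The identity of $\cC^a$ is equivariantly homotopic, within $\cC^a$, to a map with values in $\cC^{a-\tau/4}$.
\end{pro}

\begin{proof}
Let $0<\mu\leq\tau/4$. We first construct an equivariant homotopy $k_s:\cC^{a+\mu}\to\cC$, starting at the inclusion, such that
\begin{equation}\label{eq k}
\bP(k_su)\leq\bP(u)+\mu/2,\qquad\bP(k_1u)\leq a-\mu,\qquad d(k_su,u)\leq C\mu,
\end{equation}
with $C$ independent of $\mu$.

Apply Proposition \ref{pro small} with $\eta=\mu/4$, and let $F=\cE^{W_1}_\de$. Extend $S$ from $\cU$ to $H^1(M)$ by composing with $\chi_1$. At bounded energy, $\chi_1$ moves points by $O(\sqrt\de)$ in $L^1$. Take $\de$ so small that this is at most $\mu$ and Lemma \ref{lem retract} applies. Let $r_s$ be the retraction of $\{F\leq a+2\mu\}$ onto $\{F\leq a-2\mu\}$. Then $h_s$ followed by $S\circ r_s\circ R$ satisfies \eqref{eq k}.

Now let $k^j_s$ be this homotopy for $\mu_j=2^{-j}\tau$, $j\geq2$, and put $g_j=k^j_1$. On $\cC^a$, the homotopy $g_j\circ k^{j+1}_s$ joins $g_j$ to $g_jg_{j+1}$, and $k^j_s\circ g_{j+1}$ joins $g_{j+1}$ to $g_jg_{j+1}$. By \eqref{eq k}, the first takes values in $\cC^{a-\mu_j}$. The second has perimeter at most $a-\mu_{j+1}+\mu_j/2=a$. So $g_j$ and $g_{j+1}$ are homotopic within $\cC^a$, through maps at $d$-distance at most $C\mu_j$ from the identity.

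Run the $j$-th of these homotopies on the interval $[1/j,1/(j-1)]$. The result extends continuously to time $0$ by the identity. At time $1$ it equals $g_2$, which takes values in $\cC^{a-\tau/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm regular}]
Let $\theta=\tau/12$ and $b=a-2\theta$. For small $\ve$, Theorem \ref{thm main} gives a $(1,1,\theta)$-equivalence $R,S$. Lemma \ref{lem retract} gives a retraction $r:\cA_\ve^{a+\theta}\to\cA^b_\ve$, and shows that $\cA^b_\ve$ is an equivariant deformation retract of $\cA^a_\ve$. We claim that
\[
rR:\cC^a\to\cA^b_\ve\qquad\text{and}\qquad S:\cA^b_\ve\to\cC^a
\]
are equivariant homotopy inverses.

The homotopy $r\circ h'_s$ joins the identity of $\cA_\ve^b$ to $rRS$. Next, $R$ maps $\cC^{a-3\theta}$ into $\cA^b_\ve$. So on this set $SrR=SR$, and $h_s$ joins it to the inclusion within $\cC^a$. The map $g_2$ of Proposition \ref{pro deform} takes values in $\cC^{a-3\theta}$. Hence, within $\cC^a$,
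\[
SrR\simeq SrRg_2\simeq g_2\simeq\mathrm{id}.\qedhere
\]
\end{proof}

\section{Proofs of the corollaries and sharpness}

\subsection{Proofs of Corollaries \ref{cor width} and \ref{cor finite}}

\begin{proof}[Proof of Corollary \ref{cor width}]
Let $L'$ be the infimum of $\sup\bP$ over all continuous odd maps $\tilde X\to\cC$. Then $L'\leq L$. Apply Theorem \ref{thm main} with $\La=4(1+L)$. If $c$ is small, then $A,B\leq2$ and $\cE_\ve(0)>\La$, so the image of $R$ avoids $0$. Composing almost optimal families with $R$ and with $S$, and letting $\eta\to0$, we obtain
\[
\frac1{2\si}\bL_\ve(\tilde\Pi)\leq AL',\qquad L'\leq\frac B{2\si}\bL_\ve(\tilde\Pi).
\]
Letting $\ve\to0$ in the first inequality, Theorem \ref{thm known}(i) gives $L\leq L'$. So $L'=L$, and the first assertion follows. For the second, take $\La=4(1+\om_p)$ and apply $R$ and $S$ to families which are almost optimal for $\om_p$ and for $c_\ve(p)$, respectively.
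\end{proof}

\begin{proof}[Proof of Corollary \ref{cor finite}]
Let $\theta=(b-a)/3$. Choose $\ve$ so small that there is a $(1,1,\theta)$-equivalence below $b+1$ and $\cE_\ve(0)>b$. The inclusion $\cZ^a\to\cZ^b$ is homotopic to the map induced by $SR$. This map factors through $\{\cE_\ve<a+2\theta\}/\Z_2$, which is a Hilbert manifold and so has the homotopy type of a CW complex. Since $\cZ^a$ is compact, its image lies in a finite subcomplex. If $a$ is as in Theorem \ref{thm regular}, Proposition \ref{pro deform} shows that the identity of $\cZ^a$ factors up to homotopy through the inclusion $\cZ^{a-\tau/4}\to\cZ^a$.
\end{proof}

\subsection{The powers of $\ve$ are optimal}\label{sec sharp}

\begin{pro}
For every $n\geq1$ there is a closed manifold $(M^{n+1},g)$ on which, for large fixed $\La$, the conclusion of Theorem \ref{thm main} for all $\eta>0$ forces $B\geq1+c\ve$. There is another on which it forces $A\geq1+c\ve^2$. Here $c>0$ and $\ve$ is small.
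\end{pro}

\begin{proof}
An equivariant map preserves the fixed set of every subgroup of $G$.

For $B$, let $M=(\R/2\Z)^{n+1}$ be flat, and consider functions which are odd in $x_1$ and in $x_2$. Such an element of $\cC$ jumps across the whole of $\Sigma=\{x_1\in\Z\}\cup\{x_2\in\Z\}$. Its perimeter is therefore at least $a_0=2^{n+2}$. Let $z$ be the distance from $\Sigma$, multiplied by the sign of $\sin(\pi x_1)\sin(\pi x_2)$. The set $\{z=s\}$ has area $a_0(1-2|s|)$ for $|s|<\frac12$. With $q$ and $\rho$ as in Proposition \ref{pro crit}, the function $u=q(z/\ve)$ is odd in $x_1$ and $x_2$, and
\[
\cE_\ve(u)=\frac{a_0}{2\si}\int_\R\rho(s)(1-2\ve|s|)_+\,ds\leq a_0(1-c\ve).
\]
Since $\bP(Su)\geq a_0$, we get $B\geq1+c\ve$.

For $A$, let $M=(\R/2\Z)\times(\R/\Z)^n$ with the metric $dt^2+w(t)^{2/n}dx^2$, where $w=2-\cos2\pi t$. The set $\{0<t<1\}$ defines an element of $\cC$ which is odd in $t$ and has perimeter $2$. Its image under $R$ is odd in $t$, so it vanishes on $\{t\in\Z\}$. Split each $t$-circle into four intervals of length $\frac12$, and note that $w\geq1+t^2$ on $[0,\frac12]$. It suffices to show that every $u:[0,\frac12]\to[-1,1]$ of class $H^1$ with $u(0)=0$ satisfies
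\[
\int_0^{1/2}(1+t^2)\,e\,dt\geq\si+c\ve^2 .
\]
We may assume that the left side is at most $2\si$. Then $|u|\leq\frac12$ on $[0,\ell\ve]$ for a fixed $\ell>0$, so $J=\int t^2e\geq c\ve^2$. Some $t_1\in[\frac14,\frac12]$ has $W(u(t_1))\leq64\ve J$. Hence
\[
\int_0^{1/2}e\geq\int_0^{|u(t_1)|}\sqrt{2W}\geq\si-CW(u(t_1))\geq\si-C\ve J .
\]
Adding $J$ gives the claim for small $\ve$.
\end{proof}

\end{document}
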